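\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ball}{\mathsf{B}}

\title{Random permutations acting on $k$--tuples are near--Ramanujan\\ for $k$ up to $n^{1/2-o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $r\ge2$ and $\epsilon>0$. We show that, with high probability, the Schreier graph of $r$ uniformly random permutations of $[n]$ acting on $k$--tuples of distinct elements has all non--trivial eigenvalues at most $2\sqrt{2r-1}+\epsilon$ in absolute value, for every $k\le\sqrt n/(\log n)^{A}$, where $A=A(r,\epsilon)$. The previous range, due to Cassidy, was $k\le n^{\alpha}$ with $\alpha<1/20$. More generally, we prove strong convergence in all irreducible representations of $S_n$ of dimension between $2$ and $\exp(n^{1/2-o(1)})$.

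The proof uses neither the polynomial method nor estimates for word maps. We resample the permutations along a sparse random matching. This produces independent signs in a power of a non--backtracking operator, and turns any exponential bound on such powers into a better one.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Random regular graphs and non--backtracking operators}

For a finite $2r$--regular graph $G$, write $\lambda(G)$ for the norm of its adjacency operator on functions of mean zero. By the Alon--Boppana bound \cite{Alon,Nilli}, $\lambda(G)\ge2\sqrt{2r-1}-o(1)$ as the number of vertices grows. Friedman \cite{Friedman} proved Alon's conjecture that a random graph comes arbitrarily close to this value; see also \cite{Bordenave}.

Friedman's graphs are the first members of a family. Let $\sigma=(\sigma_1,\dots,\sigma_r)$ consist of independent uniformly random elements of $S_n$, let $[n]_k$ be the set of $k$--tuples of distinct elements of $[n]$, and let $G_{n,r,k}$ be the Schreier graph of $\sigma$ acting on $[n]_k$. Friedman's theorem concerns $k=1$. At the other end, $G_{n,r,n}$ is a random Cayley graph of $S_n$. Kassabov \cite{Kassabov} constructed bounded generating sets for which the Cayley graphs of $S_n$ expand, but we know of no uniform spectral gap for random generators. It is therefore natural to ask how large $k$ can be taken.

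A uniform gap for fixed $k$ was found by Friedman, Joux, Roichman, Stern and Tillich \cite{FJRST}. The near--optimal gap was obtained for $k=2$ by Bordenave and Collins \cite{BC19}, and for each fixed $k$ by Chen, Garza--Vargas, Tropp and van Handel \cite{CGTV}. The largest range known to us is the following.

\begin{thm}[Cassidy \cite{Cassidy}]\label{thm:cassidy}
Fix $r\ge2$, $\alpha<\frac1{20}$ and $\epsilon>0$. If $1\le k_n\le n^\alpha$, then $\lambda(G_{n,r,k_n})\le2\sqrt{2r-1}+\epsilon$ with probability tending to $1$.
\end{thm}

Our main result replaces $\frac1{20}$ by $\frac12$.

\begin{thm}\label{thm:graph}
Fix $r\ge2$ and $\epsilon>0$. There are $A,c>0$ such that, for large $n$,
\[
\PP\left[\lambda(G_{n,r,k})\le2\sqrt{2r-1}+\epsilon\ \text{ for all }\ 1\le k\le\frac{\sqrt n}{(\log n)^A}\right]\ge1-n^{-c}.
\]
\end{thm}

\begin{rem}
At the top of this range, a graph on $M$ vertices is specified by $(\log M)^{2+o(1)}$ random bits. The corresponding exponent in \cite{Cassidy} is about $20$.
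\end{rem}

Theorem \ref{thm:cassidy} is proved by the polynomial method of \cite{CGTV}, starting from a bound on expected characters of words. We start instead from a bound on non--backtracking operators. Let $\mathcal A=\{x_1^{\pm1},\dots,x_r^{\pm1}\}$ be the letters of the free group $F_r$, and put $\sigma_w=w(\sigma_1,\dots,\sigma_r)$ for $w\in F_r$.

\begin{defn}
A \emph{non--backtracking system} of size $D$ and bound $Q\ge1$ is a family $b=(b_s)_{s\in\mathcal A}$ of $D\times D$ matrices such that
\[
b_{s^{-1}}b_s=0\quad(s\in\mathcal A),\qquad\sum_{|w|=t}\|b_w\|^2\le Q^2\quad(t\ge0).
\]
Here $b_w=b_{s_t}\cdots b_{s_1}$ for a reduced word $w=s_t\cdots s_1$.
\end{defn}

The \emph{level} of a Young diagram $\mu\vdash n$ is $n-\mu_1$. Let $\rho$ be the permutation representation of $S_n$ on $\ell^2([n]_k)$, and let $V_{n,k}$ be the sum of its isotypic components of level in $(k/2,k]$. A system defines an operator
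\[
B=B(\sigma)=\sum_{s\in\mathcal A}b_s\otimes\rho(\sigma_s),\qquad\text{with}\qquad B^t=\sum_{|w|=t}b_w\otimes\rho(\sigma_w).
\]
It preserves $\V=\C^D\otimes V_{n,k}$, and we write $\|\cdot\|_\V$ for the norm of a restriction to $\V$.

\begin{thm}\label{thm:nb}
Fix $r\ge2$, $Q\ge1$ and $\beta>1$. There are $A,c>0$ such that the following holds for large $n$. If $k,D\ge1$ satisfy
\begin{equation}\label{eq:range}
k(k+\log D)\le\frac{n}{(\log n)^A},
\end{equation}
then every non--random non--backtracking system of size $D$ and bound $Q$ satisfies
\[
\PP\left[\|B^t\|_\V\le(\log n)^A\beta^t\ \text{ for all }t\ge0\right]\ge1-n^{-c}.
\]
\end{thm}

\begin{rem}
Several ingredients come from earlier work. Reducing strong convergence to non--backtracking operators with matrix coefficients is an idea of Bordenave and Collins \cite{BC19}, and the product form of the Green function used for this is classical, see \cite{Lalley}. Resampling by switchings is central in the work of Huang and Yau \cite{HY}. Mohanty, O'Donnell and Paredes \cite{MOP} exploit random signs on a fixed locally sparse graph. Lemma \ref{lem:signs} rests on the classical splitting of a multiplication operator into creation and annihilation parts. This splitting is developed for matrix concentration in \cite{BKNPW}, and our use of it was suggested by the quantum query arguments of Zhandry \cite{Zhandry} and Liu \cite{Liu}. Lemma \ref{lem:haagerup} combines the proof of Haagerup's inequality \cite{Haagerup} with the use of orientations to bound spectral radii, as in \cite{Hayes}. Our contribution is the self--improving estimate of \S\S\ref{subsec:resampling}--\ref{subsec:bound}, together with the bounds for tuples in \S\S\ref{subsec:small}--\ref{subsec:crowded} on which it depends.
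\end{rem}

\subsection{Strong convergence}

Let $\lambda$ also denote the left regular representation of $F_r$. Random unitary representations $\pi_n$ of $F_r$ \emph{converge strongly} to $\lambda$ if $\|\pi_n(z)\|\to\|\lambda(z)\|$ in probability for every $z\in\C[F_r]$. Let $\phi_n:F_r\to S_n$ be the homomorphism $w\mapsto\sigma_w$, and let $\rho^\mu$ be the irreducible representation of $S_n$ indexed by $\mu$. Cassidy \cite{Cassidy} proves strong convergence of $\rho^\mu\circ\phi_n$ uniformly over levels between $1$ and $n^\alpha$, for $\alpha<\frac1{20}$. We extend this range and also allow a tensor factor.

\begin{thm}\label{thm:strong}
Fix $r\ge2$, $z\in\C[F_r]$ and $\epsilon>0$. There are $A,c>0$ such that the following holds for large $n$. Let $k,D\ge1$ satisfy \eqref{eq:range}, and let $\theta:F_r\to U(D)$ be any non--random representation. Then, with probability at least $1-n^{-c}$,
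\[
\Big|\big\|\big(\theta\otimes(\rho^\mu\circ\phi_n)\big)(z)\big\|-\|\lambda(z)\|\Big|\le\epsilon
\]
for all $\mu\vdash n$ with $1\le n-\mu_1\le k$.
\end{thm}

\begin{cor}\label{cor:irreps}
Fix $r\ge2$, $z\in\C[F_r]$ and $\epsilon>0$. There are $A,c>0$ such that, for large $n$, with probability at least $1-n^{-c}$,
\[
\big|\|(\rho^\mu\circ\phi_n)(z)\|-\|\lambda(z)\|\big|\le\epsilon\qquad\text{whenever}\qquad1<\dim\rho^\mu\le\exp\left(\frac{\sqrt n}{(\log n)^A}\right).
\]
\end{cor}

For comparison, the analogous statement for Haar random elements of $SU(n)$ was proved up to dimension $\exp(n^{1/42-\delta})$ by Magee and de la Salle \cite{MdlS}, and up to $\exp(n^{1/3-\delta})$ by Chen, Garza--Vargas and van Handel \cite{CGV}.

\begin{rem}
For $k=1$, Theorem \ref{thm:strong} allows $\log D\le n/(\log n)^A$. This is optimal up to the power of the logarithm. Indeed, let $\theta$ be the direct sum of $\rho^{(n-1,1)}\circ\phi$ over all $\phi\in\hom(F_r,S_n)$. Then $\log D\le(r+1)n\log n$, and the tensor product always has an invariant vector. Bordenave and Collins \cite{BC23} treat arbitrary matrix coefficients, which are more general than ours, in dimension up to $n^{\sqrt{\log n}}$.
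\end{rem}

\begin{rem}
Our method stops at $\sqrt n$. It produces fewer than $n/k$ random signs, and needs more than $\log\dim\V$ of them, which is of order $k\log n$. We obtain no bound for random Cayley graphs of $S_n$.
\end{rem}

\subsection{Overview of paper}

In \S\ref{sec:background} we collect facts about the symmetric group, Schreier graphs and random signs. In \S\ref{sec:deduction} we deduce Theorems \ref{thm:strong} and \ref{thm:graph} and Corollary \ref{cor:irreps} from Theorem \ref{thm:nb}, which is proved in \S\ref{sec:proof}. No earlier strong convergence theorem is used.

\section{Background}\label{sec:background}

\subsection*{A note on notation}

In a reduced word $s_t\cdots s_1$, the letter $s_1$ acts first. The ball of radius $m$ in $F_r$ is $\Ball_m$. We write $1_X$ both for an indicator function and for multiplication by it. A statement holds \emph{for large $n$} if it holds beyond a threshold depending only on the parameters that have been fixed. The threshold never depends on $k$, $D$, $\theta$ or $b$.

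\subsection{Symmetric group}

We use two standard facts, see \cite{Diaconis}. By Young's rule, $\rho^\mu$ occurs in $\ell^2([n]_k)$ exactly when $n-\mu_1\le k$, and the trivial representation occurs once. By Frobenius' formula, the sum of all transpositions acts in $\rho^\mu$ as the sum of the contents (column index minus row index) of the boxes of $\mu$.

We identify a transposition $\tau$ with its two--point support. On $\ell^2([n]_k)$, define
\[
\Delta_\tau=\frac{1-\rho(\tau)}2,\qquad C=\frac1{kn}\sum_\tau\Delta_\tau .
\]
Each $\Delta_\tau$ is an orthogonal projection, and it annihilates $\delta_I$ if the tuple $I$ has no entry in $\tau$.

\begin{lem}\label{lem:casimir}
The operator $C$ commutes with $\rho(S_n)$, and $0\le C\le1$. If $k\le n/2$, then $C\ge\frac18$ on $V_{n,k}$.
\end{lem}

\begin{proof}
The transpositions form a conjugacy class, and each tuple meets at most $kn$ of them. This gives the first two claims. If $\mu$ has level $j$, its contents sum to at most $\binom{n-j}2+\binom j2=\binom n2-j(n-j)$. So $\sum_\tau\Delta_\tau\ge j(n-j)/2$ on this component, which is at least $kn/8$ when $k/2<j\le n/2$.
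\end{proof}

\begin{lem}\label{lem:dimension}
If $2k\le\sqrt n$, and both $\mu$ and its transpose $\mu'$ have level at least $k$, then $\dim\rho^\mu\ge2^k$.
\end{lem}

\begin{proof}
Transposing if necessary, assume $\mu_1\ge\sqrt n$. Then $\mu$ contains a diagram with $2k$ boxes in the first row and $k$ boxes below it. Put $1,\dots,k$ at the start of the first row. Any $k$ of the remaining $2k$ numbers can be placed below the first row of a standard tableau. By the branching rule, $\dim\rho^\mu\ge\binom{2k}k\ge2^k$.
\end{proof}

\subsection{Schreier graphs}

Let $G_\sigma=G_{n,r,1}$. It has an edge labelled $x_i$ from $a$ to $\sigma_i(a)$, for each $a\in[n]$ and $i\in[r]$. A reduced word $w$ and a vertex $a$ determine a non--backtracking path from $a$ to $\sigma_w(a)$, which we call the \emph{$w$--path from $a$}. The ball of radius $m$ about a vertex is the union of the paths of length at most $m$ starting there.

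A subgraph $Z\subseteq G_\sigma$ extends to an $F_r$--set $\widetilde Z$ by attaching an infinite tree along each missing edge. Let $\rho_Z$ be the representation of $F_r$ on $\ell^2(\widetilde Z)$. If the $w$--path from $a$ in $G_\sigma$ lies in $Z$, then it is also the $w$--path from $a$ in $\widetilde Z$. For $f\in\C[F_r]$ we write $\rho(f)=\sum_wf(w)\rho(\sigma_w)$, and we write $\rho_1$ for $\rho$ when $k=1$.

The next lemma is the usual count of coincidences, as in \cite{BS}.

\begin{lem}\label{lem:exposure}
Suppose some edges of $G_\sigma$ have been revealed, that $X\subseteq[n]$ contains their endpoints, and that $|X|+J\le n/2$. Let $a\in X$ and $|w|\le J$. The conditional probability that the $w$--path from $a$ ends in $X$ and uses an unrevealed edge is at most $2J(|X|+J)/n$.
\end{lem}

\begin{proof}
Reveal the path step by step. A step along an unrevealed edge leads to a vertex that is uniform on at least $n/2$ candidates. So with probability at most $2(|X|+J)/n$ it leads into $X$ or to an earlier vertex of the path. On the event in question, the last such step does this. Otherwise it would reach a vertex outside $X$ meeting only one revealed edge. The path would then have to continue, and it could only do so along an unrevealed edge.
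\end{proof}

\subsection{$C^*$--algebras of free groups}

Lower bounds on norms follow from upper bounds, by the following known consequence of Powers' theorem \cite{Powers} that the reduced $C^*$--algebra $C^*_\lambda(F_r)$ is simple for $r\ge2$. Compare \cite[Lemma 5.14]{MdlS}.

\begin{lem}\label{lem:lower}
Given $z\in\C[F_r]$ and $\epsilon>0$, there are $z_1,\dots,z_m\in\C[F_r]$ and $\delta>0$ with the following property. Every non--zero unitary representation $\pi$ with $\|\pi(z_i)\|\le\|\lambda(z_i)\|+\delta$ for all $i\le m$ satisfies $\|\pi(z)\|\ge\|\lambda(z)\|-\epsilon$.
\end{lem}

\begin{proof}
Enumerate the elements with coefficients in $\mathbb Q(\sqrt{-1})$ as $z_1,z_2,\dots$, and suppose $\pi_m$ is a counterexample for $z_1,\dots,z_m$ and $\delta=1/m$. Along a free ultrafilter, $y\mapsto\lim\|\pi_m(y)\|$ is a non--zero $C^*$--seminorm. It is dominated by the reduced norm and is strictly smaller at $z$. This contradicts simplicity.
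\end{proof}

\subsection{Random signs}

\begin{lem}\label{lem:signs}
Let $X,X'$ be operators on a finite dimensional Hilbert space $\V$, and let $P_1,\dots,P_N$ be mutually orthogonal projections on $\V$. Let $q\ge\log\dim\V$ be a positive integer. Write $P_E=\sum_{j\in E}P_j$ and
\[
M=\|X'\|\max_{|E|\le2q}\|XP_E\|+\|X\|\max_{|E|\le2q}\|P_EX'\|.
\]
If $\varepsilon_1,\dots,\varepsilon_N$ are independent uniform signs, then $Y=X\big(\sum_j\varepsilon_jP_j\big)X'$ satisfies $\PP[\|Y\|>eM]\le e^{-q}$.
\end{lem}

\begin{proof}
Let $Y$ act by multiplication on $L^2(\{\pm1\}^N;\V)$. Expand a function as $\psi=\sum_E\psi_E\prod_{j\in E}\varepsilon_j$. Then $Y=Y_++Y_-$, where
\[
(Y_+\psi)_E=\sum_{j\in E}XP_jX'\psi_{E\setminus\{j\}},\qquad(Y_-\psi)_E=\sum_{j\notin E}XP_jX'\psi_{E\cup\{j\}}.
\]
Suppose $\psi$ has degree less than $2q$, and put $\alpha=\max_{|E|\le2q}\|XP_E\|$. By orthogonality of the $P_j$,
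\[
\|Y_+\psi\|^2\le\alpha^2\sum_E\sum_{j\in E}\|P_jX'\psi_{E\setminus\{j\}}\|^2\le\alpha^2\sum_{E'}\|X'\psi_{E'}\|^2\le\alpha^2\|X'\|^2\|\psi\|^2.
\]
Since $Y_-$ is the adjoint of $(Y^*)_+$, the same argument bounds $\|Y_-\psi\|$ by the second term of $M$ times $\|\psi\|$. Hence $Y$, and likewise $Y^*$, has norm at most $M$ on functions of degree less than $2q$. Each raises the degree by at most one. Applying $(Y^*Y)^q$ to constant functions gives $\E\operatorname{Tr}(Y^*Y)^q\le M^{2q}\dim\V$, and Markov's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:strong} from Theorem \ref{thm:nb}}\label{sec:deduction}

In this section, implied constants in $\ll$ depend only on $r$, $z$ and $\epsilon$.

\begin{lem}\label{lem:green}
Let $z=z^*\ne0$ be supported in $\Ball_m$, with $m\ge1$, and let $\epsilon>0$. There are $\nu\in(0,1)$, $Q$ and $d$ with the following property. For every real $\zeta$ with $|\zeta|\ge\|\lambda(z)\|+\epsilon$, there are a non--backtracking system $b$ of size $d$ and bound $Q$, and vectors $\xi,\eta\in\C^d$ of norm at most $Q$, such that $g=(\zeta-\lambda(z))^{-1}\delta_e$ satisfies
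\[
g(w)=\nu^{|w|}\langle b_w\xi,\eta\rangle\qquad(w\ne e).
\]
\end{lem}

\begin{proof}
Define $\nu$ by $\nu^m=\|\lambda(z)\|/(\|\lambda(z)\|+\epsilon)$. Let $\mathcal C_s$ be the set of reduced words whose rightmost letter is $s$. Call $f\in\ell^2(F_r)$ \emph{harmonic} on $\mathcal C_s$ if $(\zeta-\lambda(z))f$ vanishes there. For $\varphi\in\C^{\Ball_m}$, extended by zero, put
\[
E_s\varphi=\sum_{j\ge0}\big(\zeta^{-1}1_{\mathcal C_s}\lambda(z)\big)^j(1-1_{\mathcal C_s})\varphi .
\]
This function is harmonic on $\mathcal C_s$ and agrees with $\varphi$ off $\mathcal C_s$. The $j$th term is supported in $\Ball_{m(j+1)}$ and has norm at most $\nu^{mj}\|\varphi\|$.

The values of $\lambda(z)f$ on $\mathcal C_s$ depend only on the values of $f$ on $\mathcal C_s\cup\Ball_m$, and the compression of $\zeta-\lambda(z)$ to $\ell^2(\mathcal C_s)$ is invertible. So any $f$ harmonic on $\mathcal C_s$ agrees with $E_s(f|_{\Ball_m})$ on $\mathcal C_s\cup\Ball_m$, a set which contains $\Ball_ms$. Define operators $a_s$ on $\C^{\Ball_m}$ by $(a_s\varphi)(u)=(E_s\varphi)(us)$.

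Let $w=s_t\cdots s_1$ be reduced, with $t\ge1$, and let $f$ be harmonic on $\mathcal C_{s_1}$. Right translations commute with $\lambda(z)$, so $u\mapsto f(us_j\cdots s_1)$ is harmonic on $\mathcal C_{s_{j+1}}$. By induction, with $a_w=a_{s_t}\cdots a_{s_1}$,
\begin{equation}\label{eq:transfer}
f(uw)=\big(a_w(f|_{\Ball_m})\big)(u)\qquad(u\in\Ball_m).
\end{equation}
Since $a_{s_1}\varphi$ depends only on the values of $\varphi$ off $\mathcal C_{s_1}$, taking $f=E_{s_1}\varphi$ gives
\[
\sum_{|w|=t}\|a_w\varphi\|^2\le|\Ball_m|\sum_s\sum_{|u|\ge t-m}|(E_s\varphi)(u)|^2\ll\nu^{2t}\|\varphi\|^2 .
\]
Summing over an orthonormal basis, $\sum_{|w|=t}\|a_w\|^2\ll\nu^{2t}$.

Let $e_{ss'}$ be the matrix units on $\C^{\mathcal A}$, and set $b_s=\nu^{-1}\sum_{s'\ne s^{-1}}e_{ss'}\otimes a_s$. Then $b_{s^{-1}}b_s=0$ and
\[
b_w=\nu^{-t}\sum_{s'\ne s_1^{-1}}e_{s_ts'}\otimes a_w,
\]
so $b$ is a system with bound $\ll1$. Finally, $g$ is harmonic on every $\mathcal C_s$, and $\|g\|_2\le1/\epsilon$. By \eqref{eq:transfer} we may take $\xi=(2r-1)^{-1}\mathbf 1\otimes g|_{\Ball_m}$ and $\eta=\mathbf 1\otimes\delta_e$.
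\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
By Lemma \ref{lem:lower} it is enough to prove the upper bound on the norm. Replacing $z$ by $z^*z$, we may assume $z=z^*\neq0$. Every level from $1$ to $k$ occurs in one of the $O(\log n)$ spaces $V_{n,k'}$ with $k'=\lfloor k/2^j\rfloor\ge1$. So it suffices to treat the representation $\pi(w)=\theta(w)\otimes\rho(\sigma_w)$ on $\C^D\otimes V_{n,k}$.

Fix $\zeta$ with $\|\lambda(z)\|+\epsilon\le|\zeta|\le\|z\|_1$, and apply Lemma \ref{lem:green}. The matrices $b_s\otimes\theta(s)$ form a system of size $dD$ and bound $Q$, whose operator on $\C^d\otimes\C^D\otimes V_{n,k}$ is $B=\sum_sb_s\otimes\pi(s)$. Let $A_0,c_0$ be given by Theorem \ref{thm:nb} for $\beta=\nu^{-1/2}$, and take $A=A_0+1$. With probability at least $1-n^{-c_0}$, we have $\|B^t\|\le(\log n)^{A_0}\nu^{-t/2}$ for all $t$. Assume this holds.

For $|u|=m$ and $t\ge m$, let $g_{u,t}\in\C[F_r]$ be the restriction of $g$ to the words of length $t$ whose leftmost $m$ letters form $u$. Then
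\[
\pi(g_{u,t})=\nu^t\pi(u)(\eta^*b_u\otimes1)B^{t-m}(\xi\otimes1),\qquad\text{so}\qquad\|\pi(g_{u,t})\|\ll(\log n)^{A_0}\nu^{t/2}.
\]
Thus $\Gamma=\lim_t\pi(g1_{\Ball_t})$ exists, and $\|\Gamma\|\ll(\log n)^{A_0}$.

For $t\ge3m$, the element $(\zeta-z)(g1_{\Ball_t})-e$ is the restriction of $(\zeta-z)(g1_{\Ball_t})$ to words of length greater than $t-m$. Each translate $hg_{u,t'}$ with $|h|\le m$ is supported on words of a single length. So this element is a combination, with boundedly many terms and bounded coefficients, of such translates with $t-2m<t'\le t$. Its image under $\pi$ therefore tends to zero, and $(\zeta-\pi(z))\Gamma=1$.

It follows that $\pi(z)$ has no eigenvalue within distance $c'(\log n)^{-A_0}$ of $\zeta$, where $c'>0$ depends only on $r,z,\epsilon$. A union bound over $O((\log n)^{A_0})$ values of $\zeta$ gives $\|\pi(z)\|\le\|\lambda(z)\|+\epsilon$ with probability at least $1-n^{-c_0/2}$.
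\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph} and Corollary \ref{cor:irreps}]
Apply Theorem \ref{thm:strong} with $D=1$ and $k=\lfloor\sqrt n/(\log n)^A\rfloor$, where we may assume $A\ge1$. For Theorem \ref{thm:graph}, take $\theta$ trivial and $z=\sum_{s\in\mathcal A}s$. Then $\|\lambda(z)\|=2\sqrt{2r-1}$ by Kesten's theorem \cite{Kesten}, and Young's rule gives the claim.

For the corollary, let $\theta$ run over the $2^r$ homomorphisms $F_r\to\{\pm1\}$, one of which is $\mathrm{sgn}\circ\phi_n$. If $1<\dim\rho^\mu<2^k$, then by Lemma \ref{lem:dimension} either $\mu$ or $\mu'$ has level between $1$ and $k$. Since $\rho^\mu\cong\mathrm{sgn}\otimes\rho^{\mu'}$, the corollary follows with $A+1$ in place of $A$.
\end{proof}

\section{Proof of Theorem \ref{thm:nb}}\label{sec:proof}

\subsection{Overview of proof}

Suppose the theorem is known for some $\beta>1$. We will deduce it for a smaller $\beta$. Think of the entries of a tuple as $k$ particles that move through $G_\sigma$ by following the same word.

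By Lemma \ref{lem:casimir}, at a constant cost we may insert $C$ at the middle step of a power of $B$. We sample the sum defining $C$ along a random matching, so sparse that a given step has only a small probability $\gamma$ of involving it. We then modify $\sigma$ at random along the matching during the $L$ steps on either side of the middle one, where $L$ is of order $\log\log n$. This causes a relative error of about $\gamma^{1/2}$, and it makes the middle step a sum with independent signs.

Lemma \ref{lem:signs} bounds this sum in terms of $B^L$ cut down to the tuples that meet a small set. In \S\ref{subsec:small} we show that these cut--down operators have no exponential growth. So we gain $\beta^{-L}$ and lose only $\gamma^{-1}$.

The modification would be harmful if the transposition used at the middle step were often used at a nearby step as well. This requires particles to be close together, and \S\ref{subsec:crowded} shows that they rarely are after a further run of $B$.

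Throughout this section, constants in $O(\cdot)$ depend only on $r$.

\subsection{Sparse subgraphs}

Put $C_0=40\log(2^{r+2}e)$. For an integer $R\ge1$, call $\sigma$ \emph{$R$--sparse} if every subgraph of $G_\sigma$ with $v\le ne^{-C_0R}$ vertices has at most $(1+\frac1{20R})v$ edges.

\begin{lem}\label{lem:sparse}
The tuple $\sigma$ is $R$--sparse with probability at least $1-n^{-1/2}$.
\end{lem}

\begin{proof}
A violating set of $v$ vertices spans at least $m=v+\lfloor v/(20R)\rfloor+1$ edges, and $m-v\ge\frac12+\frac v{40R}$. Choose the set, and choose $m$ of the $rv$ edges leaving its vertices. They all end in the set with probability at most $(v/n)^m$. So a violation with $v$ vertices has probability at most
\[
(en/v)^v2^{rv}(v/n)^m\le(v/n)^{1/2}\big(2^re\cdot e^{-C_0/40}\big)^v=n^{-1/2}\sqrt v\,4^{-v}.
\]
Now sum over $v\geq1$.
\end{proof}

\begin{lem}\label{lem:haagerup}
Let $\sigma$ be $R$--sparse, and let $f\in\C[F_r]$ be supported on words of length $j\le R$. If $Z\subseteq G_\sigma$ has at most $ne^{-C_0R}$ vertices, then
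\[
\|\rho_Z(f)\|\le2(j+1)\|f\|_2.
\]
If $X\subseteq[n]$ and $|X|(2r+1)^R\le ne^{-C_0R}$, the same bound holds for $\|\rho_1(f)1_X\|$ and $\|1_X\rho_1(f)\|$.
\end{lem}

\begin{proof}
Let $\eta=1/(20R)$. By sparsity and the max--flow min--cut theorem, each edge of $Z$ can split a unit of mass between its two ends so that every vertex receives at most $1+\eta$. Give the mass of each other edge of $\widetilde Z$ to the end further from $Z$. The \emph{weight} $p$ of a directed edge is the mass given to its origin. Opposite directed edges have total weight $1$, and the edges leaving a vertex have total weight at most $1+\eta$. Hence:
\begin{equation}\label{eq:flow}
\text{the non--backtracking continuations of $e$ have total weight at most $p(e)+\eta$.}
\end{equation}

Call a non--backtracking path \emph{heavy} if all its edges have weight at least $0.45$. We claim that at most two heavy paths of a given length $\le R$ start at any vertex. At most two heavy edges leave a vertex. If there are two, each has weight at most $0.6$. By \eqref{eq:flow}, the later edges of a path through either of them then have weight at most $0.65$, so none has two heavy continuations. This proves the claim.

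Given a non--backtracking path $e_1,\dots,e_j$, let $t$ be the last index with $p(e_t)\ge\frac12$, or $0$ if there is none. By \eqref{eq:flow}, the path $e_1,\dots,e_t$ is heavy. So is the reverse of $e_{t+1},\dots,e_j$. Thus the path consists of two heavy paths, of lengths $t$ and $j-t$, that run from its ends to a common vertex.

For $\psi\in\ell^2(\widetilde Z)$, let $\psi_t(a)^2$ be the sum of $|\psi|^2$ at the starting points of the heavy paths of length $t$ that end at $a$, with one term for each path. By the claim, $\|\psi_t\|^2\le2\|\psi\|^2$. A pair of paths ending at $a$ is determined by the word it spells, so Cauchy--Schwarz gives
\[
|\langle\rho_Z(f)\psi,\psi'\rangle|\le\|f\|_2\sum_{t=0}^j\sum_a\psi_t(a)\psi'_{j-t}(a)\le2(j+1)\|f\|_2\|\psi\|\|\psi'\|.
\]
For the last statement, take $Z$ to be the union of the balls of radius $j$ about the points of $X$, and use adjoints.
\end{proof}

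\subsection{Tuples that meet a small set}\label{subsec:small}

For $S\subseteq[n]$, let $\widehat S\subseteq[n]_k$ be the set of tuples with an entry in $S$.

\begin{prop}\label{prop:small}
Given $\Theta\ge1$, there is $A_1=A_1(r,\Theta)$ such that the following holds for large $n$. Let $1\le L\le R\le\Theta\log\log n$ and $q\ge k$ be integers with $kq\le n/(\log n)^{A_1}$. With probability at least $1-2n^{-1/2}$, the tuple $\sigma$ is $R$--sparse and
\[
\|1_{\widehat S}\,\rho(f)\|\le(\log n)^2\|f\|_2
\]
for all $S$ with $|S|\le4q$ and all $f$ supported on words of length $L$.
\end{prop}

\begin{proof}
Put
\[
j=\lceil\log_2n\rceil,\qquad J=2Lj,\qquad m=5q(2r+1)^L,\qquad N_0=m(1+J^2).
\]
If $A_1$ is large enough, then $N_0(2r+1)^R\le ne^{-C_0R}$ and $2e(2r+1)kJN_0\le n$.

\emph{Step 1: an unlikely event.} A \emph{configuration} consists of vertices $a_1,\dots,a_m$, reduced words $w_1,\dots,w_m$ of length at most $J$, and a list of $J$ indices in $[k]$ for each word. It determines $mJ$ paths in order: for $t=1,\dots,m$, take the $w_t$--paths from $a_i$, with $i$ running through the list of $w_t$. The configuration is \emph{realized} if each path ends in $\{a_1,\dots,a_m\}$ and has an edge lying on no earlier path.

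By Lemma \ref{lem:exposure}, a given configuration is realized with probability at most $(2JN_0/n)^{mJ}$. There are at most $n^m((2r+1)k)^{mJ}$ configurations. So the probability that any is realized is at most $n^me^{-mJ}\le n^{-m}$. From now on, assume that none is realized and that $\sigma$ is $R$--sparse.

Fix $S$ and $f$. We may assume $f\ge0$ and $\|f\|_2=1$. Let $S^+$ be the set of vertices within distance $L$ of $S$, so that $k+|S^+|\le m$. Let $\T$ be the set of tuples with at least $J^3$ entries in $S^+$.

\emph{Step 2: $\|\rho(f)1_\T\|\le4(L+1)$.} Suppose not. The matrix $H=1_\T\rho(f^*f)1_\T$ is symmetric with non--negative entries. Let $I\in\T$ be a point where a non--negative top eigenvector of $H$ is largest. With $h=(f^*f)^j$, which is non--negative, symmetric and supported in $\Ball_J$, we get
\[
\sum_wh(w)1[\sigma_wI\in\T]\ge\|H\|^j>4^j(2L+2)^{2j}.
\]
Now let $Z$ be any subgraph with at most $N_0$ vertices that contains the entries of $I$. For each entry $i$, Lemma \ref{lem:haagerup} gives
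\[
\sum_wh(w)1[\text{the $w$--path from $i$ lies in $Z$}]\le\langle\rho_Z(h)\delta_i,1_Z\rangle\le\sqrt n\,(2L+2)^{2j}.
\]
Since $k\sqrt n\le4^j$, there is $w\in\Ball_J$ such that $\sigma_wI\in\T$ and none of the $w$--paths from the entries of $I$ lies in $Z$.

At least $J^3$ of these paths end in $S^+$. At any one step the particles cross distinct edges, so an edge lies on at most $J$ of the paths. Each path therefore shares an edge with at most $J^2$ paths, itself included. Choosing greedily, we find $J$ edge--disjoint paths that end in $S^+$, each with an edge outside $Z$.

Let $a_1,\dots,a_k$ be the entries of $I$, and extend this to a list $a_1,\dots,a_m$ containing $S^+$. Start with $Z$ consisting of these vertices and no edges. Apply the construction above $m$ times, each time adding the $J$ chosen paths to $Z$. The graph $Z$ never has more than $N_0$ vertices, and we obtain a realized configuration. This is a contradiction.

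\emph{Step 3: the remaining tuples.} Let $\psi\in\ell^2([n]_k)$ vanish on $\T$. Write tuples as $(i_1,\dots,i_k)$, and put $\psi_d(a)=\|1_{\{i_d=a\}}\psi\|$ for $d\in[k]$ and $a\in[n]$. By the triangle inequality,
\[
\|1_{\{i_d=a\}}\rho(f)\psi\|\le(\rho_1(f)\psi_d)(a).
\]
For $a\in S$, the right side involves only the values of $\psi_d$ on $S^+$. By Lemma \ref{lem:haagerup},
\[
\|1_{\widehat S}\,\rho(f)\psi\|^2\le\sum_{d=1}^k\|1_S\rho_1(f)1_{S^+}\psi_d\|^2\le(2L+2)^2\sum_{d=1}^k\|1_{S^+}\psi_d\|^2\le(2L+2)^2J^3\|\psi\|^2 .
\]
Together with Step 2, this gives $\|1_{\widehat S}\,\rho(f)\|\le(2L+2)(J^{3/2}+2)\le(\log n)^2$.
\end{proof}

The adjoint $B(\sigma)^*$ is the operator of the system $b^\sharp_s=b_{s^{-1}}^*$, which has the same bound as $b$. Taking $f(w)=\|b_w\|$ and $f(w)=\|b^\sharp_w\|$, we see that on the event of Proposition \ref{prop:small},
\begin{equation}\label{eq:small}
\|1_{\widehat S}B^L\|,\ \|B^L1_{\widehat S}\|\le Q(\log n)^2\qquad(|S|\le4q).
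\end{equation}

\subsection{Crowded particles}\label{subsec:crowded}

Fix $L\ge1$, and let $\mathcal G=\Ball_{4L}\setminus\{e\}$. An entry $i$ of a tuple $I$ is \emph{crowded} if $\sigma_g(i)$ is an entry of $I$ for some $g\in\mathcal G$. Let $\omega(I)$ be the fraction of entries that are crowded. We also regard $\omega$ as a multiplication operator. A vertex is \emph{cyclic} if it is fixed by $\sigma_g$ for some $g\in\mathcal G$.

\begin{lem}\label{lem:crowded}
Suppose that $\sigma$ is $R$--sparse, $2\ell+4L\le R$ and $k(2r+1)^R\le ne^{-C_0R}$. Then every system of bound $Q$ satisfies
\[
\|\omega B^\ell\|\le4Q(R+1)^2(2r+1)^{4L}.
\]
\end{lem}

\begin{proof}
Fix $I$, view it as a subset of $[n]$, and put $o(h)=|\sigma_hI\cap I|/k=\langle\rho_1(h)1_I,1_I\rangle/k$. By Lemma \ref{lem:haagerup} and duality, $\sum_{|h|=j}o(h)^2\le4(j+1)^2$ for each $j\le R$. Moreover,
\[
\omega(\sigma_wI)\le\sum_{g\in\mathcal G}o(w^{-1}gw).
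\]
The centralizer of $g\ne e$ is cyclic, and $|u^t|\ge|t|$ for $u\ne e$. So the map $w\mapsto w^{-1}gw$ is at most $(4\ell+1)$--to--one on words of length $\ell$. Its values lie in $\Ball_R$. By Cauchy--Schwarz,
\[
\sum_{|w|=\ell}\omega(\sigma_wI)^2\le|\mathcal G|^2(4\ell+1)\cdot4(R+1)^3\le16(R+1)^4(2r+1)^{8L}.
\]
This holds for every $I$. The lemma follows from the inequality $\|\omega B^\ell\psi\|^2\le Q^2\sum_{|w|=\ell}\|\omega\rho(\sigma_w)\psi\|^2$.
\end{proof}

\subsection{Resampling}\label{subsec:resampling}

Fix a letter $s\in\mathcal A$. For $\kappa\in S_n$, let $\sigma\kappa$ be the $r$--tuple obtained from $\sigma$ by replacing $\sigma_s$ with $\sigma_s\kappa$. This replaces $\sigma_{s^{-1}}$ with $\kappa^{-1}\sigma_{s^{-1}}$ and changes no other letter.

Let $1\le N\le n/10$. Independently of $\sigma$, choose a uniformly random set $\M$ of $N$ disjoint transpositions, and let $\kappa$ be the product of a uniformly random subset of $\M$. For $\tau\in\M$, let $\kappa_\tau$ be $\kappa$ with the factor $\tau$ removed if it is present. Let $\tau_0$ be a uniformly random element of $\M$, and put $\kappa_0=\kappa_{\tau_0}$. We write $\PP'$ and $\E'$ for probability and expectation conditional on $\sigma$. Define
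\[
\gamma=\frac{2Nk}{n-1},\qquad P_\tau=\Delta_\tau\prod_{\tau'\in\M\setminus\{\tau\}}(1-\Delta_{\tau'})\quad(\tau\in\M).
\]
The $P_\tau$ are mutually orthogonal projections that preserve $V_{n,k}$. By symmetry,
\begin{equation}\label{eq:mean}
\E'\sum_{\tau\in\M}\Delta_\tau=\gamma C\le\gamma.
\end{equation}
Given $\M\setminus\{\tau_0\}$ and $\kappa_0$, the transposition $\tau_0$ is uniform on at least half of all transpositions. So if a vector $\psi$ depends only on $\sigma$, $\M\setminus\{\tau_0\}$ and $\kappa_0$, then
\begin{equation}\label{eq:conditional}
N\,\E'\|\Delta_{\tau_0}\psi\|^2\le2\gamma\,\E'\|\psi\|^2.
\end{equation}

Call $\tau\in\M$ \emph{critical} for a tuple $I$ if there are $\kappa'\in\langle\M\rangle$ and a reduced word $v$ of length $L$ with the following property. When $I$ is moved along $v$ using $\sigma\kappa'$, some particle is in $\tau$ at time $L$, and some particle is in $\tau$ at an earlier time.

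\begin{lem}\label{lem:critical}
Suppose that $k\le\sqrt n$, that $L=o(\log n)$, and that $G_\sigma$ has at most $\sqrt n$ cyclic vertices. Then, for large $n$ and every $I$,
\[
\E'\,\#\{\tau\in\M\text{ critical for }I\}\le e^{O(L)}\gamma\big(\omega(I)+n^{-1/2}\big).
\]
\end{lem}

\begin{proof}
Form $G'$ from $G_\sigma$ by identifying the two points of each $\tau\in\M$. Its degrees are at most $4r$. For every $\kappa'\in\langle\M\rangle$, a particle following a reduced word under $\sigma\kappa'$ traces a non--backtracking path in $G'$. Call an entry $i$ of $I$ \emph{isolated} if the ball of radius $2L$ about $i$ in $G'$ is a tree and contains no other entry.

Suppose $\tau$ is critical, and let $i$ be the starting point of a particle that is in $\tau$ at time $L$. If the earlier visit was made by the same particle, its path contains a closed non--backtracking path in $G'$. Otherwise another entry is within distance $2L$ of $i$ in $G'$. In both cases $i$ is not isolated. So the number of critical transpositions is at most $e^{O(L)}$ times the number of entries that are not isolated and lie within distance $L$ of a matched vertex.

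A given crowded entry lies within distance $L$ of a matched vertex with probability at most $e^{O(L)}N/n$.

Now let $i$ be an entry that is not crowded. Explore the ball of radius $2L$ about $i$ in $G'$. For each vertex reached, reveal whether it is matched and, if so, its partner. At most $e^{O(L)}$ vertices are examined. Given the past, a vertex not yet revealed is matched with probability at most $4N/n$, and its partner is then uniform on at least $n/2$ vertices.

Call a partner \emph{bad} if it is cyclic, or lies within distance $4L$ in $G_\sigma$ of an entry of $I$ or of an earlier partner. There are at most $e^{O(L)}\sqrt n$ bad choices at each stage. If no partner is bad, the balls of radius $2L$ in $G_\sigma$ about $i$ and about the partners are disjoint trees containing no entry other than $i$. In the explored ball, each is attached to an earlier one by a single identification, so $i$ is isolated. Hence $i$ fails to be isolated with probability at most $e^{O(L)}(N/n)n^{-1/2}$.

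Summing over the entries and using $Nk/n\le\gamma$ proves the lemma.
\end{proof}

\subsection{Obtaining the bound}\label{subsec:bound}

Fix $r$ and $Q$, and let $\mathsf P(\beta)$ be the assertion of Theorem \ref{thm:nb} for a given $\beta$. By Cauchy--Schwarz,
\begin{equation}\label{eq:trivial}
\|B^t\|\le\sum_{|w|=t}\|b_w\|\le Q(2r)^{t/2},
\end{equation}
so $\mathsf P(\sqrt{2r})$ holds.

\begin{prop}\label{prop:improve}
There is $C_2=C_2(r)>\log\sqrt{2r}$ such that, for $1<\beta\le\sqrt{2r}$, the assertion $\mathsf P(\beta)$ implies $\mathsf P(\beta')$, where
\[
\log\beta'=\log\beta-\frac{(\log\beta)^2}{C_2}.
\]
\end{prop}

The iterates of $\beta\mapsto\beta'$ decrease to $1$, so Proposition \ref{prop:improve} implies Theorem \ref{thm:nb}. The rest of the paper is devoted to its proof.

\subsubsection{Parameters}

Let $A$ be the exponent in $\mathsf P(\beta)$. We may assume $A\ge2$. With $C_1=C_1(r)\ge1$ to be fixed in the proof of Lemma \ref{lem:compare}, put
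\begin{gather*}
\Lambda=(\log n)^A,\qquad L=\left\lceil\frac{96\log\Lambda}{\log\beta}\right\rceil,\qquad\ell=\left\lceil\frac{C_1L}{\log\beta}\right\rceil,\\
T=2\ell+2L+1,\qquad R=2\ell+4L,\qquad q=\lceil k\log n+\log D\rceil.
\end{gather*}
Then $R\le\Theta\log\log n$ for some $\Theta$ depending only on $r,A,\beta$. In particular, $e^{O(L)}$ and $\beta^T$ are bounded by fixed powers of $\log n$. For large $n$, any fixed polynomial in $Q$ and $R$ is at most $\min(\log n,e^L)$.

Choose $A'\ge\max(A,A_1(r,\Theta)+2)$ such that $\Lambda\beta^T\le(\log n)^{A'}$. Assume \eqref{eq:range} with exponent $A'$, and fix a system $b$. Then $k\le\sqrt n$, and the hypotheses on the parameters in Proposition \ref{prop:small} and Lemma \ref{lem:crowded} hold. Let $N$ be the least integer for which $\gamma\ge\beta^{-2L/3}$. For large $n$ we have $N\le n/10$ and
\begin{equation}\label{eq:gamma}
\beta^{-2L/3}\le\gamma\le2\beta^{-2L/3}.
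\end{equation}

Call $\sigma$ \emph{good} if
\begin{enumerate}
\item $\|B(\sigma)^t\|_\V\le\Lambda\beta^t$ for all $t\ge0$;
\item the event of Proposition \ref{prop:small} holds;
\item there are at most $\sqrt n$ cyclic vertices.
\end{enumerate}
By Lemma \ref{lem:exposure} with $X$ a single vertex, the expected number of cyclic vertices is $e^{O(L)}$. So $\sigma$ is good with probability at least $1-n^{-c_0}$, for some fixed $c_0>0$. Goodness is unchanged if $b$ is replaced by $b^\sharp$.

\subsubsection{The resampled operator}

Write $U(\sigma)=B(\sigma)^L$. For a letter $s$, put
\[
W=b_s\otimes\rho(\sigma_s),\qquad Y=U(\sigma\kappa)\,W\Big(\sum_{\tau\in\M}P_\tau\Big)U(\sigma\kappa).
\]
The middle factor $W$ uses the original $\sigma$.

\begin{lem}\label{lem:Y}
There is a fixed $c_1>0$ such that, with probability at least $1-n^{-c_1}$, the tuple $\sigma$ is good and for every letter $s$,
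\begin{equation}\label{eq:verygood}
\PP'[\sigma\kappa_0\text{ is not good}]\le n^{-c_1},\qquad\E'\|Y\|_\V\le\Lambda^3\beta^L.
\end{equation}
\end{lem}

\begin{proof}
The tuple $\sigma'=\sigma\kappa$ is uniformly distributed and independent of $(\M,\kappa)$. Let $\varepsilon_\tau=-1$ if $\tau$ is a factor of $\kappa$, and $\varepsilon_\tau=1$ otherwise. Then $\sigma_s=\sigma'_s\kappa$ and $\rho(\kappa)P_\tau=\varepsilon_\tau P_\tau$. Therefore
\[
Y=X\Big(\sum_{\tau\in\M}\varepsilon_\tau P_\tau\Big)X',\qquad X=U(\sigma')\big(b_s\otimes\rho(\sigma'_s)\big),\quad X'=U(\sigma').
\]
Conditional on $\sigma'$ and $\M$, the $\varepsilon_\tau$ are independent uniform signs.

Suppose $\sigma'$ is good. Then $\|X\|_\V\le Q\Lambda\beta^L$ and $\|X'\|_\V\le\Lambda\beta^L$. Let $E\subseteq\M$ have at most $2q$ elements, and let $S$ be the union of their supports. Then $P_E=P_E1_{\widehat S}=1_{\widehat S}P_E$. Applying \eqref{eq:small} to $S$ and to $\sigma'_s(S)$ gives
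\[
\|P_EX'\|\le Q(\log n)^2,\qquad\|XP_E\|\le Q^2(\log n)^2.
\]
Since $q\ge\log\dim\V$ and $q\ge\log n$, Lemma \ref{lem:signs} shows that, with conditional probability at least $1-1/n$,
\[
\|Y\|_\V\le2eQ^2(\log n)^2\Lambda\beta^L\le\tfrac12\Lambda^3\beta^L .
\]

Thus $\PP[\|Y\|_\V>\frac12\Lambda^3\beta^L]\le n^{-c_0}+n^{-1}$. Also $\sigma\kappa_0$ is uniformly distributed, so it fails to be good with probability at most $n^{-c_0}$. Apply Markov's inequality to the conditional probabilities of these events given $\sigma$. The lemma follows, because $\|Y\|\le e^{O(L)}$ always holds, by \eqref{eq:trivial}.
\end{proof}

\subsubsection{The error from resampling}

From now on, fix $\sigma$ as in Lemma \ref{lem:Y}, and abbreviate $B=B(\sigma)$ and $U=U(\sigma)$. For a random family of vectors $(X_\tau)_{\tau\in\M}$, write
\[
\|X\|_*^2=\E'\sum_{\tau\in\M}\|X_\tau\|^2=N\,\E'\|X_{\tau_0}\|^2.
\]

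\begin{lem}\label{lem:compare}
Let $\Pi$ be an orthogonal projection on $\C^D$ with $\Pi b_{s^{-1}}=0$. Let $\xi\in\V$ be a unit vector, and put
\[
\varphi=B^\ell\xi,\qquad X_\tau=\Pi\Delta_\tau U\varphi,\qquad\widetilde X_\tau=\Pi P_\tau U(\sigma\kappa)\varphi .
\]
Then
\[
\|X\|_*\le\gamma^{1/2}\Lambda\beta^{\ell+L},\qquad\|X-\widetilde X\|_*\le\gamma\Lambda^3\beta^{\ell+L}.
\]
The same holds for the system $b^\sharp$.
\end{lem}

\begin{proof}
Goodness gives $\|U\varphi\|=\|B^{\ell+L}\xi\|\le\Lambda\beta^{\ell+L}$, so the first bound follows from \eqref{eq:mean}. Since $P_\tau=P_\tau\Delta_\tau$, the norm $\|X-\widetilde X\|_*$ is at most the sum of the $\|\cdot\|_*$ norms of the three families
\begin{align*}
X^{(1)}_\tau&=(\Delta_\tau-P_\tau)U\varphi,\\
X^{(2)}_\tau&=\Delta_\tau\big(U-U(\sigma\kappa_\tau)\big)\varphi,\\
X^{(3)}_\tau&=\Pi\Delta_\tau\big(U(\sigma\kappa_\tau)-U(\sigma\kappa)\big)\varphi.
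\end{align*}

\emph{The first family.} The projections $\Delta_\tau$ with $\tau\in\M$ commute, so
\[
\|X^{(1)}_\tau\|^2\le\sum_{\tau'\in\M\setminus\{\tau\}}\|\Delta_\tau\Delta_{\tau'}U\varphi\|^2.
\]
By \eqref{eq:conditional} and then \eqref{eq:mean}, $\|X^{(1)}\|_*\le\sqrt2\,\gamma\Lambda\beta^{\ell+L}$.

\emph{The second family.} By \eqref{eq:conditional},
\[
\|X^{(2)}\|_*^2\le2\gamma\,\E'\big\|\big(U-U(\sigma\kappa_0)\big)\varphi\big\|^2.
\]
Put $B_0=B(\sigma\kappa_0)$. Then
\[
B-B_0=b_s\otimes\rho(\sigma_s)\big(1-\rho(\kappa_0)\big)+b_{s^{-1}}\otimes\big(1-\rho(\kappa_0)\big)\rho(\sigma_s^{-1}).
\]
The operator $\frac12(1-\rho(\kappa_0))$ is a projection dominated by $\sum_{\tau\in\M}\Delta_\tau$. So \eqref{eq:mean} gives $\E'\|(B-B_0)\psi\|^2\le16Q^2\gamma\|\psi\|^2$ for every fixed vector $\psi$. Now telescope:
\[
\big(U-U(\sigma\kappa_0)\big)\varphi=\sum_{t=0}^{L-1}B_0^t(B-B_0)B^{\ell+L-1-t}\xi .
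\]
All these operators preserve $\V$. On the event that $\sigma\kappa_0$ is good, we use $\|B_0^t\|_\V\le\Lambda\beta^t$ in each term. On the complementary event, we bound the left side by \eqref{eq:trivial} and use \eqref{eq:verygood}. This yields
\[
\|X^{(2)}\|_*\le\sqrt{2\gamma}\,\big(4QL\Lambda^2\gamma^{1/2}+n^{-c_1/2}e^{O(L)}\Lambda\big)\beta^{\ell+L}\le7QL\gamma\Lambda^2\beta^{\ell+L}.
\]

\emph{The third family.} Expand both copies of $U$ as sums over reduced words $v=s_L\cdots s_1$. Since $\Pi b_{s^{-1}}=0$, only words with $s_L\ne s^{-1}$ contribute. For such a word, suppose that
\[
\Delta_\tau\Big(\rho\big((\sigma\kappa_\tau)_v\big)-\rho\big((\sigma\kappa)_v\big)\Big)\delta_I\ne0.
\]
Then the trajectories of $I$ under $\sigma\kappa_\tau$ and $\sigma\kappa$ differ, and at least one of them ends with a particle in $\tau$. Consider the first step at which they differ. Either its letter is $s$ and both have a particle in $\tau$ just before it, or its letter is $s^{-1}$ and both have a particle in $\tau$ just after it. As $s_L\ne s^{-1}$, this visit occurs before time $L$. So $\tau$ is critical for $I$.

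Regard $\varphi$ as a $\C^D$--valued function on $[n]_k$. By the preceding paragraph and \eqref{eq:trivial},
\[
\|X^{(3)}_\tau\|^2\le4Q^2(2r)^L\sum_{I:\ \tau\text{ critical for }I}\|\varphi(I)\|^2.
\]
Lemma \ref{lem:critical} now gives
\[
\|X^{(3)}\|_*^2\le e^{O(L)}\gamma\big(\|\omega\varphi\|\|\varphi\|+n^{-1/2}\|\varphi\|^2\big).
\]
We have $\|\varphi\|\le\Lambda\beta^\ell$, and $\|\omega\varphi\|\le e^{O(L)}$ by Lemma \ref{lem:crowded}. Hence
\[
\|X^{(3)}\|_*^2\le e^{C_1L}\gamma\big(\Lambda\beta^\ell+n^{-1/2}\Lambda^2\beta^{2\ell}\big)
\]
for a constant $C_1$ depending only on $r$. This fixes $C_1$. There is no circularity: $\ell$ entered the constant only through a polynomial in $R$, which is at most $e^L$ for large $n$. Since $e^{C_1L}\le\beta^\ell$ and $\gamma\beta^{2L}\ge1$, we conclude that $\|X^{(3)}\|_*^2\le2\gamma^2\Lambda\beta^{2\ell+2L}$.

Adding the three bounds proves the lemma for $b$. The proof applies equally to $b^\sharp$, because goodness is the same for the two systems.
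\end{proof}

\subsubsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop:improve}]
Fix a letter $s$ and unit vectors $\xi,\eta\in\V$. Put $\varphi=B^\ell\xi$ and $\varphi'=(B^*)^\ell\eta$. Let $\Pi$ and $\Pi'$ be the orthogonal projections onto $(\ker b_s)^\perp$ and the range of $b_s$. Then
\[
b_s=\Pi'b_s\Pi,\qquad\Pi b_{s^{-1}}=0,\qquad\Pi'b^\sharp_s=0.
\]
Let $X_\tau$ and $\widetilde X_\tau$ be as in Lemma \ref{lem:compare}, and define
\[
X'_\tau=\Pi'\rho(\sigma_s)\Delta_\tau\rho(\sigma_s)^{-1}U^*\varphi',\qquad\widetilde X'_\tau=\Pi'\rho(\sigma_s)P_\tau\rho(\sigma_s)^{-1}U(\sigma\kappa)^*\varphi'.
\]

Replacing $\sigma_s$ by $\sigma_s\kappa$ is the same as replacing $\sigma_{s^{-1}}$ by $\sigma_{s^{-1}}(\sigma_s\kappa\sigma_s^{-1})$. Given $\sigma$, conjugation by $\sigma_s$ preserves the law of $(\M,\kappa)$. So $X'$ and $\widetilde X'$ are the families of Lemma \ref{lem:compare} for the system $b^\sharp$ and the letter $s^{-1}$, and they obey the same bounds as $X$ and $\widetilde X$.

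By \eqref{eq:mean} and the definition of $Y$,
\[
\gamma\langle UWCU\varphi,\varphi'\rangle=\E'\sum_{\tau\in\M}\langle WX_\tau,X'_\tau\rangle,\qquad
\E'\langle Y\varphi,\varphi'\rangle=\E'\sum_{\tau\in\M}\langle W\widetilde X_\tau,\widetilde X'_\tau\rangle .
\]
By Cauchy--Schwarz and Lemma \ref{lem:compare}, these two quantities differ by at most
\[
Q\big(2\gamma^{3/2}\Lambda^4+\gamma^2\Lambda^6\big)\beta^{2\ell+2L}\le\gamma^{3/2}\Lambda^7\beta^{2\ell+2L}.
\]
By \eqref{eq:verygood}, the second has modulus at most $\Lambda^5\beta^{2\ell+L}$. Dividing by $\gamma$ and using \eqref{eq:gamma},
\[
\big|\langle B^{\ell+L}WCB^{\ell+L}\xi,\eta\rangle\big|\le\big(\Lambda^7\gamma^{1/2}+\Lambda^5\gamma^{-1}\beta^{-L}\big)\beta^{2\ell+2L}\le3\Lambda^7\beta^{T-L/3}.
\]

Summing over the $2r$ letters turns $W$ into $B$. By Lemma \ref{lem:casimir}, $C$ commutes with $B$ and its inverse on $\V$ has norm at most $8$. Since $\Lambda^8\le\beta^{L/12}$, we obtain
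\[
\|B^T\|_\V\le48r\Lambda^7\beta^{T-L/3}\le\beta^{T-L/4}.
\]
Put $C_2=4(2C_1+5\log\sqrt{2r})$. Then $T\le C_2L/(4\log\beta)$, so $\|B^T\|_\V\le(\beta')^T$. Finally, write any $t\ge0$ as a multiple of $T$ plus a remainder, and apply goodness to the remainder. This gives
\[
\|B^t\|_\V\le\Lambda\beta^T(\beta')^t\le(\log n)^{A'}(\beta')^t .
\]
It holds for every $\sigma$ as in Lemma \ref{lem:Y}, hence with probability at least $1-n^{-c_1}$. This is $\mathsf P(\beta')$, and the proof of Theorem \ref{thm:nb} is complete.
\end{proof}

\end{document}
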